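\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Probcr{{\rm Prob}_{cr}}
\def\Ecr{E_{\rm cr}}
\def\Tone{{\mathbb T}}
\def\cF{{\cal F}}
\def\cG{{\cal G}}
\def\dist{{\rm dist}}
\def\eps{\varepsilon}

\title{Finding the lowest crossing in 2D critical percolation faster than the exploration path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider critical site percolation on the triangular lattice in a box of
side $n$. How many sites must be inspected to find out whether the box
has an occupied crossing? The exploration path, which produces the lowest
crossing, inspects $n^{7/4+o(1)}$ sites. We show that this exponent is not
optimal. For some $c>0$ there is an algorithm that never errs, inspects
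$O(n^{7/4-c})$ sites on average, and returns the lowest crossing if there
is one. We also give an algorithm that decides whether there is a crossing
and inspects each site with probability $O(n^{-1/4-c})$.
\end{abstract}

\section{Introduction}

The standard way to find out whether a planar region has an occupied
crossing is to look for the lowest one. One follows the interface between
occupied and vacant sites from a corner of the region, and erases loops.
At criticality, in a box of side $n$, this means inspecting about
$n^{7/4}$ sites, although the lowest crossing itself has only about
$n^{4/3}$. The question is whether some other method does better by a
power of $n$. We show that the answer is yes.

\subsection{Statement of the main result}

Let $\Tone$ be the triangular lattice. We identify the site
$x+ye^{i\pi/3}$ with $(x,y)\in{\mathbb Z}^2$, and measure distances with
the maximum norm in these coordinates. Let $\Lambda_n=\{1,\dots,n\}^2$.
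A \emph{box} of side $n$ is a translate of $\Lambda_n$. The sites are
independently \emph{occupied} or \emph{vacant}, with probability $1/2$
each. We write $\Probcr$ and $\Ecr$ for probability and expectation,
including any auxiliary randomness.

Constants $C,C_1,C_2,\dots$ are positive and finite, and $C$ may change
from line to line. The notation $a\asymp b$ means that $a/b$ is bounded
above and below by such constants.

\smallskip\noindent
\emph{Algorithms.} An algorithm \emph{queries} the states of sites one at
a time. Its next query may depend on the earlier answers and on
independent randomness. Its output must be correct for every
configuration. Its \emph{cost} is the expected number of queries. Its
\emph{revealment} is the maximum, over all sites $v$, of the probability
that $v$ is queried.

Our main result is the following.

\begin{theorem}\label{thm:cost}
There are constants $c,C>0$ with the following property. For every $n$
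there is an algorithm of cost at most $Cn^{7/4-c}$ that decides whether
$\Lambda_n$ has an occupied left-right crossing and, if it does, returns
the lowest one.
\end{theorem}

For the decision problem, the queries can be spread out over the box.

\begin{theorem}\label{thm:reveal}
There are constants $c,C>0$ with the following property. For every $n$
there is an algorithm of revealment at most $Cn^{-1/4-c}$ that decides
whether $\Lambda_n$ has an occupied left-right crossing.
\end{theorem}

\noindent
\emph{Remarks.}

\noindent
(i) The exploration path was used as an algorithm by Benjamini, Kalai and
Schramm~\cite{BKS}. By the work of Smirnov and Werner~\cite{SW} its cost
is $n^{7/4+o(1)}$. Schramm and Steif~\cite{SS} randomized its starting
point and obtained revealment $n^{-1/4+o(1)}$. In the other direction, an
inequality of O'Donnell and Servedio~\cite{OS} shows that every algorithm
has cost at least $n^{3/2+o(1)}$.

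The problem of finding the true exponent is discussed by Peres, Schramm,
Sheffield and Wilson~\cite{PSSW}, whose simulations of random-turn Hex
suggest a value below $7/4$, and by Garban and Steif~\cite{GS}. To our
knowledge, the exponents $7/4$ and $1/4$ have not been improved before.

\smallskip\noindent
(ii) The closest result in spirit is that of Damron, Hanson and
Sosoe~\cite{DHS1,DHS2}. Answering a question of Kesten and
Zhang~\cite{KZ}, they showed that the shortest crossing is shorter than
the lowest one by a power of $n$. The idea of taking a rare but very
profitable shortcut at one of many scales is theirs. Our difficulty is
that an algorithm has to discover its shortcuts, and pays for the attempts
that fail. For how the lowest crossing behaves near the boundary, see van
den Berg and J\'arai~\cite{BJ}.

\smallskip\noindent
(iii) We do not determine the optimal exponent, and our constant $c$ is
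very small. We count only queries, not the computation done between them.

\smallskip\noindent
(iv) The key step, Proposition~\ref{prop}, uses neither conformal
invariance nor the exact value of any bulk exponent, beyond the fact that
the two-arm exponent is less than $1$. We expect it to carry over to bond
percolation on the square lattice, but we do not write this out.

\subsection{Notation, definitions and key ingredients}

\emph{Arcs and diagrams.} We view sites as hexagons. Let $S$ be a box.
Its \emph{boundary sites} are those with a neighbour outside $S$. The
edges that separate an occupied hexagon of $S$ from a vacant one form
disjoint \emph{interfaces}. Each is either a loop or an \emph{arc}, whose
two ends lie on the boundary $\partial S$. We orient interfaces so that
the occupied side is on the left.

The \emph{diagram} of $S$ consists of the states of the boundary sites
and the way in which the arcs pair up their ends. It determines whether
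$S$ has a crossing. If $S$ is cut into smaller boxes, then their diagrams
determine the diagram of $S$. Let
\[
 T(n)=\text{the least cost of an algorithm that finds the diagram of
 $\Lambda_n$}.
\]

The \emph{exploration of $S$} queries the boundary sites and then traces
the arcs, one after another in a fixed order, each from its initial
point. It finds the diagram of $S$. We say that it \emph{visits} a set if
it queries a site of that set. Let $S'\subset S$ be a smaller box. We will
often use the following two facts.
\begin{itemize}
\item Every site of $S'$ that is queried by the exploration of $S$ is
also queried by the exploration of $S'$.
\item Whether the exploration of $S$ visits $S'$ depends only on the
sites outside $S'$.
\end{itemize}

\smallskip\noindent
\emph{Arms.} For $1\le m<n$, let $\pi(m,n)$ be the probability that the
annulus $\{m\le|v|\le n\}$ is crossed both by an occupied and by a vacant
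path. Put $\pi(m,n)=1$ if $m\ge n$. Besides the Russo-Seymour-Welsh (RSW)
theorem and the FKG inequality, we use three known facts.

\begin{itemize}
\item[(F1)] (\cite{Kesten}, \cite[Section 4]{Nolin}.) We have
$\pi(l,n)\asymp\pi(l,m)\pi(m,n)$ for $l\le m\le n$. Changing a radius by
a bounded factor changes $\pi$ by a bounded factor. At the cost of a
constant factor, the two arms can be made to end on prescribed sides of
the outer box, and to continue through prescribed disjoint corridors of
fixed shape.

\item[(F2)] (\cite{SW}, with quasi-multiplicativity.) As $n/m\to\infty$,
we have $\pi(m,n)=(m/n)^{1/4+o(1)}$. The probability of two disjoint
occupied arms and one vacant arm is $(m/n)^{2/3+o(1)}$. The probability of
one arm in a half-plane is $(m/n)^{1/3+o(1)}$.

\item[(F3)] (\cite[Section 5.2]{Nolin}.) The probability of three arms of
alternating types in a half-plane is at most $C(m/n)^2$.
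\end{itemize}

\smallskip\noindent
\emph{Cells.} We will cut boxes into smaller boxes of a fixed side $r$,
called \emph{cells}. For a box $S$ made up of cells, let
\[
 X(S)=\text{the number of cells visited by the exploration of $S$}.
\]
For $s\ge r$ put $\mu(s)=(s/r)^2\pi(r,s)$. By (F1) and (F2), for
$r\le t\le s$,
\begin{equation}\label{eq:compare}
 \pi(r,t)\le C(s/t)^{1/2}\pi(r,s),\qquad
 (t/s)^2\mu(s)\le\mu(t)\le C(t/s)^{3/2}\mu(s).
\end{equation}

\begin{lemma}\label{lem:moments}
Let $S$ be a box of side $s$ made up of cells.
\begin{itemize}
\item[(i)] For each integer $m\ge1$ we have
$\Ecr X(S)^m\le C(m)\,\mu(s)^m$.
\item[(ii)] For $r\le d\le s$, the expected number of visited cells within
distance $d$ of $\partial S$ is at most $C(d/s)^{1/2}\mu(s)$.
\end{itemize}
\end{lemma}

Thus the exploration of $\Lambda_{Mr}$ visits at most $CM^2\pi(r,Mr)$
cells on average. Finding the diagram of each of them gives
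$T(Mr)\le CM^2\pi(r,Mr)T(r)$. The theorems follow from the fact that the
constant here can be made as small as we like.

\begin{proposition}\label{prop}
For every $\eps>0$ there are integers $M\ge2$ and $r_0$ such that
\[
 T(Mr)\le\eps\,M^2\,\pi(r,Mr)\,T(r),\qquad r\ge r_0.
\]
\end{proposition}

\subsection{Outline}

The idea is as follows. From time to time an arc spirals inwards and
nearly encloses its own tip, leaving only a narrow gate. We can then
inspect the gate, which is cheap. With probability bounded away from $0$,
the result shows that the enclosed region cannot affect the diagram, and
we skip that region. Such spirals are rare, but they can occur at every
scale. Over many scales we skip almost the whole exploration, and the
inspections cost only a small fraction of what they save.

Lemma~\ref{lem:moments} is proved in Subsection 2.1. In Subsection 2.2 we
prove Proposition~\ref{prop}, apart from a lemma which says that the
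spirals occur. That lemma is proved in Subsection 2.3. Theorems
\ref{thm:cost} and \ref{thm:reveal} are derived in Subsections 2.4 and 2.5.

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:moments}}

The argument is a standard one; compare \cite{Nguyen,Kiss}. For a cell
$z$ and a set $F$, let $\rho(z,F)$ be the maximum of $r$ and the distance
from the centre of $z$ to $F$. A visited cell has an occupied and a vacant
arm to $\partial S$. So it is visited with probability at most
$C\pi(r,\rho(z,\partial S))$. By \eqref{eq:compare}, the sum of these
bounds over the cells within distance $d$ of $\partial S$ is at most
\[
 C\sum_{1\le i\le d/r+1}\frac sr\Big(\frac s{ir}\Big)^{1/2}\pi(r,s)
 \le C(d/s)^{1/2}\mu(s).
\]
This proves (ii). In the same way, $\sum_z\pi(r,\rho(z,F))\le C(m)\mu(s)$
whenever $F$ is the union of $\partial S$ and at most $m$ points of $S$.

For (i), take $m$ cells, not necessarily distinct, and identify them with
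their centres. Order them so that each $z_i$ is, among those remaining,
the farthest from $F_{i-1}=\partial S\cup\{z_1,\dots,z_{i-1}\}$. Put
$d_i=\rho(z_i,F_{i-1})$ and $d_{m+1}=r$, so that
$d_1\ge\dots\ge d_{m+1}$.

For each $i$ with $2d_{i+1}<d_i/3$, consider the $i$ annuli with centres
$z_1,\dots,z_i$ and radii $2d_{i+1}$ and $d_i/3$. These centres are at
distance at least $d_i$ from each other and from $\partial S$. The annuli
with larger index lie within distance $4d_{i+1}/3$ of $F_i$. Hence all the
annuli are disjoint and contained in $S$. If all $m$ cells are visited,
each annulus is crossed by two arms. By independence and (F1), this has
probability at most
\[
 \prod_{i=1}^m\pi(2d_{i+1},d_i/3)^i\le C(m)\prod_{i=1}^m\pi(r,d_i).
\]
Summing over $z_m,z_{m-1},\dots,z_1$ in this order, and over the $m!$
orderings, gives (i). \qed

\subsection{Proof of Proposition~\ref{prop}}

We use three parameters, chosen in this order: a small $\delta>0$ with
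$1/\delta$ an integer, a large multiple $K$ of $1/\delta$, and a large
integer $k$. Constants do not depend on these parameters or on $r$, unless
this is indicated. Put $M=K^k$, $n=Mr$ and $\Lambda=\Lambda_n$.

For $0\le j\le k$, cut $\Lambda$ into boxes of side $s_j=n/K^j$, the boxes
of \emph{level} $j$. The boxes of level $k$ are the cells. Unless we say
otherwise, `visited' refers to the exploration of $\Lambda$.

\smallskip\noindent
\emph{Cores and gates.} Let $Q$ be a box of level $j<k$, and put
\[
 s=s_j,\qquad u=\delta s,\qquad w=s/K=s_{j+1}.
\]
Cut $Q$ into squares of side $u$. Among the corners of these squares at
distance at least $21u$ from $\partial Q$, choose a point $x(Q)$ uniformly
at random. These choices are independent of each other and of the
configuration.

Inside $Q$ we use coordinates with origin $x(Q)$ and unit of length $u$,
and write $S_\lambda$ for the set of sites in $[-\lambda,\lambda]^2$. The
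\emph{core} of $Q$ is $S_1$. The \emph{gate} $G=G(Q)$ is the square with
centre $g=(0,4)$ whose side is $40w$ lattice steps. We take $K$ so large
that $20w\le u$. The core and the gate are then disjoint, and each is a
union of boxes of level $j+1$.

Let $\tau=\tau(Q)$ be the moment just before the exploration of $\Lambda$
first queries a site in the core, with $\tau=\infty$ if it never does. Let
$\cF_\tau$ be generated by the points $x(\cdot)$ and the answers which
that exploration has received up to time $\tau$. On $\{\tau<\infty\}$ we
make the following definitions.

\begin{itemize}
\item $Q$ is \emph{sealed} if the following holds for every configuration
that agrees with the actual one on the sites queried before $\tau$ and on
the sites queried by the exploration of $G$: no change inside the core
alters the diagram of $\Lambda$.

\item $Y=Y(Q)$ is the number of cells of the core that the current arc
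visits after time $\tau$ and before it leaves $Q$.

\item $Q$ is \emph{ripe} if
\begin{equation}\label{eq:ripe}
 \Ecr\big(Y\,I[\text{$Q$ sealed}]\,\big|\,\cF_\tau\big)\ge C_1\delta^2\mu(s),
 \qquad
 \Ecr\big(X(G)\,\big|\,\cF_\tau\big)\le C_1\delta^3\mu(s).
\end{equation}
Here $I[\cdot]$ is an indicator, and $C_1$ is an absolute constant that
will be fixed in Subsection 2.3.

\item $Q$ is \emph{closed} if it is ripe and sealed.
\end{itemize}

So $Q$ is ripe when the expected saving from inspecting the gate is much
larger than the expected price. Finally, we call a box $Q$ \emph{exposed}
if it is not contained in the core of a larger closed box.

Suppose that $Q$ lies in the core of $Q'$. Whether $Q'$ is closed is
determined by the history up to $\tau(Q')$ and by the sites of $G(Q')$.
Neither involves a site of $Q$. Hence
\begin{equation}\label{eq:outside}
 \text{$\{Q$ is exposed$\}$ depends neither on the sites of $Q$ nor on $x(Q)$.}
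\end{equation}

The next lemma says that an exposed box which is entered deeply has some
chance of being ripe.

\begin{lemma}\label{lem:ripe}
For every small $\delta$ there are $K$, $r_0$ and $p>0$ such that, for all
$k$, all $r\ge r_0$ and all boxes $Q$ of level $j<k$,
\[
\begin{split}
 \Probcr(&\text{\rm $Q$ exposed, $S_{10}$ visited})\\
 &\le\delta^3\,\Probcr(\text{\rm $Q$ visited})
 +p^{-1}\,\Probcr(\text{\rm $Q$ exposed and ripe}).
\end{split}
\]
\end{lemma}

We postpone its proof and continue with the proposition.

\smallskip\noindent
\emph{The procedure.} Run the exploration of $\Lambda$. At each time
$\tau(Q)$ at which $Q$ is ripe, interrupt it and carry out the exploration
of $G(Q)$. We call this a \emph{probe}. The probe tells us whether $Q$ is
sealed. If it is, declare \emph{void} all cells in the core of $Q$ in
which no query has yet been made. In either case resume the exploration of
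$\Lambda$ where it was interrupted.

The procedure does not skip anything, and it ends with the diagram of
$\Lambda$. Call a cell \emph{charged} if the procedure makes a query in it
and it is not void. Let $N$ be the number of charged cells.

\smallskip\noindent
\emph{Only charged cells have to be paid for.} We claim that
\begin{equation}\label{eq:reduce}
 T(Mr)\le T(r)\,\Ecr N .
\end{equation}
Let $\omega$ be the true configuration. We run the procedure on another
configuration $\omega'$, which we make up as we go along. When the
procedure first asks about a site of a cell $z$, we define $\omega'$ on
$z$ as follows.
\begin{itemize}
\item If $z$ is void, we use independent fair coins.
\item Otherwise we find the diagram of $\omega$ in $z$, by an algorithm of
cost $T(r)$. We then sample $\omega'$ on $z$ from the law of critical
percolation conditioned to have this diagram.
\end{itemize}
Up to that moment nothing has depended on the states of $\omega$ in $z$.
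So in both cases $\omega'$ on $z$ is critical percolation, independent of
the past. The procedure therefore runs with its usual law, and the
expected number of queries to $\omega$ is $T(r)\Ecr N$.

Set $\omega'=\omega$ on the cells that were never asked about. The output
is the diagram of $\Lambda$ in $\omega'$, and we must check that this is
its diagram in $\omega$. Go through the closed boxes in the reverse of the
order in which they were closed. For each, replace $\omega'$ by $\omega$
on the cells that it made void. When we come to $Q$, the sites queried
before $Q$ was closed still have their $\omega'$-values. Since $Q$ is
sealed, the replacement does not change the diagram of $\Lambda$. At the
end every cell has the same diagram as in $\omega$. This proves
\eqref{eq:reduce}.

\smallskip\noindent
\emph{Counting the charged cells.} The first query in a charged cell is
made either by the exploration of $\Lambda$ or by a probe. In the first
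case the cell is not in the core of any closed box. In the second case the
probe belongs to an exposed box. Hence $N\le N_1+N_2$, where
\[
\begin{split}
 N_1&=\text{the number of visited cells that lie in no core of a closed box},\\
 N_2&=\sum_{Q}X(G(Q))\,I[\text{$Q$ exposed and ripe}].
\end{split}
\]
For $j<k$ put
\[
 a_j=\mu(s_j)\sum_{Q\text{ of level }j}\Probcr(\text{$Q$ exposed and ripe}).
\]

Given $\cF_\tau$, the unqueried sites are independent, and $Y$, $X(G)$ and
the event that $Q$ is sealed depend only on those in $Q$. By
\eqref{eq:outside}, the inequalities \eqref{eq:ripe} therefore remain true
if we also condition on $Q$ being exposed. The exposed closed boxes have
disjoint cores, so the sum of $Y(Q)$ over these boxes is at most
$X(\Lambda)$. The first inequality in \eqref{eq:ripe} and
Lemma~\ref{lem:moments} give
\begin{equation}\label{eq:budget}
 C_1\delta^2\sum_{j<k}a_j\le\Ecr X(\Lambda)\le C\mu(n).
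\end{equation}
The second inequality in \eqref{eq:ripe} then gives
\begin{equation}\label{eq:N2}
 \Ecr N_2\le C_1\delta^3\sum_{j<k}a_j\le C\delta\,\mu(n).
\end{equation}

To bound $N_1$, fix a level $j<k$. Every cell counted by $N_1$ lies in an
exposed box $Q$ of level $j$. By Lemma~\ref{lem:moments}(ii), the expected
number of visited cells of $Q$ within distance $30u$ of $\partial Q$ is at
most
\[
 C\delta^{1/2}\mu(s_j)\,\Probcr(\text{$Q$ visited}).
\]
The other cells of $Q$ are covered by the at most $\delta^{-2}$ possible
positions of $S_{10}$. For a fixed position, the event that $Q$ is exposed
and $S_{10}$ is visited is independent of $X(S_{10})$, and
$\Ecr X(S_{10})\le C\mu(s_j)$. The actual position is uniformly
distributed. So these cells contribute to $\Ecr N_1$ at most
\[
 C\delta^{-2}\mu(s_j)\,\Probcr(\text{$Q$ exposed, $S_{10}$ visited}).
\]
Lemma~\ref{lem:moments}(i), with $s_j$ in place of $r$, and (F1) show that
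\[
 \mu(s_j)\sum_{Q\text{ of level }j}\Probcr(\text{$Q$ visited})
 \le C\mu(s_j)(n/s_j)^2\pi(s_j,n)\le C\mu(n).
\]
We now apply Lemma~\ref{lem:ripe} and sum over $Q$, to get
\[
 \Ecr N_1\le C(\delta^{1/2}+\delta)\,\mu(n)+C\delta^{-2}p^{-1}a_j .
\]
This holds for every $j<k$. By \eqref{eq:budget}, some $j$ has
$a_j\le C\delta^{-2}\mu(n)/k$. Together with \eqref{eq:N2} this yields
\[
 \Ecr N\le C\Big(\delta^{1/2}+\frac1{\delta^4pk}\Big)\,M^2\pi(r,Mr).
\]
Choose $\delta$ small, then $K$, $r_0$ and $p$ from Lemma~\ref{lem:ripe},
and then $k$ large. By \eqref{eq:reduce} the proposition follows. \qed

\subsection{Proof of Lemma~\ref{lem:ripe}}

We steer the arc along a spiral. This has a small probability, of the
order of a power of $1/K$. The important point is that, once the spiral
has been made, the expected saving has a lower bound that does not depend
on $K$. We take $r_0$ so large that all the corridors below are many
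lattice steps wide.

\smallskip\noindent
\emph{Step 1: entering $S_{10}$.} Let $A=S_{20}\setminus S_{10}$. Reveal
the points $x(\cdot)$, the sites outside $S_{20}$, the sites on the outer
boundary of $A$, and all interfaces in $A$ that have an end on that
boundary. Call this information $\cG$. This way of conditioning is used,
for example, in~\cite{GPS}. The information $\cG$ determines whether $Q$
is exposed. It also determines the exploration of $\Lambda$ up to its
first visit to $S_{10}$, if there is one.

Call an interface in $A$ \emph{crossing} if it joins the two boundaries of
$A$. Let $\Sigma$ be the event that the inner ends of the crossing
interfaces are at distance at least $\eta u$ from each other and from the
corners of $S_{10}$. We claim that $\Probcr(\Sigma^c)\to0$ as $\eta\to0$,
uniformly for large $u$.

Indeed, by RSW the probability that some inner end is within distance
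$\eta^{1/3}u$ of a corner tends to $0$. Away from the corners, two ends
within distance $\eta u$ of each other give three alternating arms in a
half-plane, from radius $C\eta u$ to radius $\eta^{1/3}u/2$. By (F3) the
probability that this happens somewhere is at most
$C\eta^{-1}\eta^{4/3}$. This proves the claim.

Fix $\eta=\eta(\delta)$ with $\Probcr(\Sigma^c)\le\delta^3/2$. The event
$\Sigma$ is independent of $\{Q\text{ visited}\}$. So the $\cG$-measurable
event
\[
 J=\{\text{$Q$ exposed, $S_{10}$ visited}\}\cap\Sigma
\]
satisfies
\begin{equation}\label{eq:J}
 \Probcr(J)\ge\Probcr(\text{$Q$ exposed, $S_{10}$ visited})
 -\tfrac12\delta^3\,\Probcr(\text{$Q$ visited}).
\end{equation}

On $J$, the exploration first reaches $S_{10}$ along a crossing interface.
Let $y$ be its inner end. Consider the sector of $A$ between this
interface and the next crossing interface on its left. In this sector, the
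unrevealed region adjacent to $S_{10}$ is bounded by a connected set of
revealed occupied sites, which includes the site to the left of $y$. We
call this set the \emph{occupied face}. Similarly there is a \emph{vacant
face} to the right of $y$. On $\Sigma$, each of the two sectors meets the
boundary of $S_{10}$ in a segment of length at least $\eta u$ next to $y$.

\smallskip\noindent
\emph{Step 2: the spiral.} Let $g^+$ and $g^-$ be the points $2w$ lattice
steps above and below $g=(0,4)$. The \emph{route} is the polygonal line
through
\[
\begin{gathered}
 (-3,7),\quad g^+,\quad (2,6),\quad (6,6),\quad (6,-6),\quad (-6,-6),\\
 (-6,2),\quad (-2,2),\quad g^-,\quad (2,2),\quad (4,2),\quad (4,0),\quad (1,0).
\end{gathered}
\]
It passes just above $g$ in the shape of a $\vee$, and goes once around
the core. It then passes just below $g$ in the shape of a $\wedge$, and
ends at the core. We prolong it backwards, within $S_{10}\setminus S_7$,
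to $y$, and from $y$ straight across $A$.

Surround the route by a \emph{corridor}. At a point $v$ of the route in
$S_7$, its half-width in lattice steps is $\frac1{10}\min(u,|v-g|)$. On
the prolongation its half-width is $\eta u/2$. The two passages near $g$
are disjoint. Call the two outer thirds of the corridor the \emph{left
lane} and the \emph{right lane}.

Let $E$ be the event that there is a path along the whole left lane whose
unrevealed sites are occupied, and a path along the whole right lane whose
unrevealed sites are vacant. Each lane can be crossed by joining crossings
of at most $C(\eta)+C\log K$ rectangles of bounded shape. By RSW, FKG and
the disjointness of the lanes,
\begin{equation}\label{eq:p}
 \Probcr(E\,|\,\cG)\ge p:=C(\eta)K^{-C_2}\qquad\text{on $J$},
\end{equation}
where $C_2$ is an absolute constant.

Suppose that $J\cap E$ occurs. Follow the path in the left lane backwards
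from the core until it first meets a revealed site. This site belongs to
the occupied face. We thus get an occupied path $\beta$ from the left of
$y$ to the core. In the same way we get a vacant path $\beta'$ from the
right of $y$ to the core.

An arc cannot cross a path whose sites all have the same state. So the arc
that enters at $y$ stays in the strip between $\beta$ and $\beta'$ until
it reaches the core. In particular $\tau<\infty$. At time $\tau$ the arc
cuts the strip into two parts. The queried sites in the part next to
$\beta$ are occupied, and those in the other part are vacant. Hence the
history up to time $\tau$ has the following properties.
\begin{itemize}
\item[(H1)] The queried sites of $S_7$ all lie in the corridor and belong
to the current arc, which has run through the whole length of the
corridor.
\item[(H2)] Let a path enter a section of the corridor in $S_7$ from the
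left side. Then the first queried site that it meets there is occupied.
For the right side, it is vacant.
\end{itemize}

\smallskip\noindent
\emph{Step 3: such a history satisfies the first condition in
\eqref{eq:ripe}.} We now condition only on $\cF_\tau$, for a history of
the kind found in Step 2. The unqueried sites are independent.

We first show that $Q$ is likely to be sealed. Consider the rectangle
\[
 g+[5w,10w]\times[-20w,20w]\subset G
\]
(in lattice steps). The corridor crosses it twice from left to right: the
$\vee$ in its upper half and the $\wedge$ in its lower half. Let $F$ be
the event that the rectangle has a crossing from bottom to top whose
unqueried sites are occupied. By RSW, $\Probcr(F\,|\,\cF_\tau)\ge C$.

On $F$, let $a$ be the last queried site of this crossing in the lower
passage. Let $b$ be the next queried site, which lies in the upper
passage. The sites between $a$ and $b$ are occupied. The upper side of the
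lower passage is its left side, so $a$ is occupied by (H2).

Now walk from $a$ backwards along the occupied side of the arc, all the
way round the core, until we reach $b$ or a neighbour of $b$. Step to $b$,
and return to $a$ along the crossing. This closed walk winds once around
the core, and all its sites except possibly $b$ are occupied. Therefore
there are no two disjoint vacant paths from the core to $\partial\Lambda$.

It follows that, outside the core, at most two interfaces join
$\partial\Lambda$ to the core. All other ends on $\partial\Lambda$ are
paired by arcs that avoid the core, and these two, if present, must be
paired with each other. So the diagram of $\Lambda$ does not depend on the
sites in the core.

The same conclusion holds for any configuration that agrees with the
actual one on the sites queried before $\tau$ and on those queried by the
exploration of $G$. Indeed, we may replace such a configuration inside $G$
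by the actual one. This does not change the diagram of $G$, and it
restores the closed walk. We have shown that $F$ implies that $Q$ is
sealed.

Next we bound $Y$ from below. Let $z$ be a cell in $S_{1/2}$, and let $z'$
be the box of half its side with the same centre. In the region
$W=[-2,3]\times[-1.5,1.5]$, the only queried sites are those along the
last leg of the route, from $(3,0)$ to $(1,0)$. This leg runs to the left,
so its left side is its lower side. Let $F_z$ be the event that $W$
contains the following two paths.
\begin{itemize}
\item A path that leaves $z'$ downwards, passes below the core, and
crosses the last leg upwards in the strip $1.5\le x\le1.9$. Its unqueried
sites are occupied.
\item A path that leaves $z'$ upwards, passes above the core, and crosses
the last leg downwards in the strip $2.1\le x\le2.5$. Its unqueried sites
are vacant.
\end{itemize}
The core is unqueried, and outside the core the two paths can be confined
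to disjoint corridors of fixed shape. By (F1),
$\Probcr(F_z\,|\,\cF_\tau)\ge C\pi(r,u)$.

On $F_z$, stop each path at its first queried site. By (H2), the first
path joins $z'$ to the occupied side of the arc, and the second joins $z'$
to its vacant side. Continue them along the two sides of the arc to its
tip. We obtain a closed curve in $S_{20}$, made up of an occupied path, a
vacant path and a segment through $z'$. The arc enters the inside of this
curve at its present tip, and it can leave only through $z'$. So it visits
$z$ before it leaves $Q$.

The events $F$ and $F_z$ depend on the disjoint regions $G$ and $W$.
Summing over $z$ and using \eqref{eq:compare}, we get
\[
 \Ecr\big(Y\,I[\text{$Q$ sealed}]\,\big|\,\cF_\tau\big)
 \ge C(u/r)^2\pi(r,u)\ge C_1\delta^2\mu(s),
\]
with an absolute constant $C_1$. This is the constant used in
\eqref{eq:ripe}.

\smallskip\noindent
\emph{Step 4: the second condition in \eqref{eq:ripe}.} Let $B$ be the
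event that $\tau<\infty$ and the second condition fails. The event
$\{\tau<\infty\}$ is contained in $\{Q\text{ visited}\}$, which is
independent of $X(G)$. For any integer $m\ge1$, the inequalities of Markov
and Jensen give
\[
 \Probcr(B)\le
 \frac{\Ecr X(G)^m}{(C_1\delta^3\mu(s))^m}\,\Probcr(\text{$Q$ visited}).
\]
The gate has side $40s/K$. By Lemma~\ref{lem:moments}(i) and
\eqref{eq:compare}, the fraction is at most $C(m,\delta)K^{-3m/2}$.

Fix $m$ with $3m/2>C_2$. Since $\eta$ does not depend on $K$, we can take
$K$ so large that
\[
 \Probcr(B)\le\tfrac12\,p\,\delta^3\,\Probcr(\text{$Q$ visited}).
\]
On $(J\cap E)\setminus B$ the box $Q$ is exposed and ripe. Hence, by
\eqref{eq:p},
\[
 \Probcr(\text{$Q$ exposed and ripe})\ge
 p\,\Probcr(J)-\tfrac12\,p\,\delta^3\,\Probcr(\text{$Q$ visited}).
\]
Together with \eqref{eq:J} this proves the lemma. \qed

\subsection{Proof of Theorem~\ref{thm:cost}}

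By (F1) there is an absolute constant $C_3$ such that
$\pi(l,m)\pi(m,n)\le C_3\pi(l,n)$ for $l\le m\le n$. Apply
Proposition~\ref{prop} with $\eps=1/(2C_3)$. We may take $r_0$ to be a
power of $M$. Iterating the proposition, we get
\[
 T(r_0M^h)\le r_0^2\,2^{-h}M^{2h}\,\pi(r_0,r_0M^h),\qquad h\ge1.
\]
By (F2) the right hand side is $2^{-h}M^{h(7/4+o(1))}$ as $h\to\infty$. So
there is a $\gamma\in[3/2,7/4)$ such that
\begin{equation}\label{eq:T}
 T(s)\le Cs^\gamma\qquad\text{whenever $s$ is a power of $M$}.
\end{equation}
From now on $M$ is fixed, and constants may depend on it.

Call a box \emph{standard} if its side $s$ is a power of $M$ (possibly
$s=1$) and it is a translate of $\Lambda_s$ by a vector in
$s{\mathbb Z}^2$. Cut $\Lambda_n$ into maximal standard boxes. At most
$Cn/s$ of them have side $s$. By \eqref{eq:T}, we can find all their
diagrams at a cost of at most $C\sum_s(n/s)s^\gamma\le Cn^\gamma$. This
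tells us whether there is a crossing.

Suppose that there is one. Surround $\Lambda_n$ by occupied hexagons on
the left and right, and by vacant hexagons on the top and bottom. Follow
the interface from the lower left corner until its occupied side reaches
the rightmost column of $\Lambda_n$. The lowest crossing $R$ is obtained
from this occupied side by erasing loops. That is, $R$ starts at the
occupied site that follows the last contact with the outer hexagons on the
left. The successor on $R$ of a site $v$ is the occupied site that follows
the last contact with $v$.

Whenever we know the diagrams of a partition of $\Lambda_n$ into boxes, we
can follow this interface from box to box. We then know the order in which
it passes through the edges on the boundaries of the boxes. This gives the
first site of $R$. It also gives the successor of $v$, provided that
$\{v\}$ is itself one of the boxes.

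We therefore move along $R$ as follows. As long as the current site lies
in a box of side larger than $1$, we split that box into its $M^2$
standard sub-boxes and find their diagrams. Only boxes that meet $R$ are
ever split.

A box $Q$ of side $s$ that meets $R$ has two disjoint occupied arms and
one vacant arm, lying outside $Q$ and reaching distance
$\dist(Q,\partial\Lambda_n)$. This event is independent of the number of
queries needed to split $Q$, whose mean is at most $Cs^\gamma$. By (F2),
the expected number of standard boxes of side $s$ with such arms is at
most
\[
 C\sum_{1\le i\le n/s}\frac ns\,i^{-0.6}\le C(n/s)^{1.4}.
\]
Since $\gamma\ge3/2$, the cost of all the splittings is at most
$C\sum_s(n/s)^{1.4}s^\gamma\le Cn^\gamma$. The theorem follows, with
$c=7/4-\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:reveal}}

We start from a variant of the algorithm of Schramm and Steif~\cite{SS}.
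Surround $\Lambda_n$ by hexagons as in Subsection 2.4. Choose a column
$\ell$ of $\Lambda_n$ uniformly at random and query its sites. Trace, in
both directions, every interface that crosses $\ell$, including those that
run along the top or the bottom. Stop tracing when the interface closes up
or meets an outer occupied hexagon. There is an occupied left-right
crossing if and only if one of the traced paths joins the left side to the
right side.

Let $r$ be the largest power of $M$ not exceeding $n^{1/8}$. Cut the plane
into cells of side $r$, with a uniformly random shift. We run the above
algorithm on a made-up configuration, as in the proof of
\eqref{eq:reduce}, but with no void cells. When it first asks about a cell
contained in $\Lambda_n$, we find the diagram of that cell at cost $T(r)$.
When it first asks about a cell that sticks out of $\Lambda_n$, we query
all sites of that cell in $\Lambda_n$. The output is correct, since it is
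determined by the diagrams.

Fix a site $v$ and a small $\theta>0$. Put
\[
 D=\max\big(r,\dist(v,\ell)\big),\qquad
 d=\max\big(r,\min(D,\dist(v,\partial\Lambda_n))\big).
\]
Suppose that the algorithm asks about the cell of $v$. Then there are an
occupied and a vacant arm around $v$ from radius $2r$ to radius $d$. There
is also an occupied arm in $\Lambda_n$, and hence in a half-plane, from
radius $2d$ to radius $D$. By (F2), this has probability at most
\[
 C(\theta)\,(r/d)^{1/4-\theta}(d/D)^{1/3-\theta},
\]
whatever the shift. Averaging over $\ell$ gives at most
$C(\theta)(r/n)^{1/4-\theta}$. If $v$ is within distance $r$ of
$\partial\Lambda_n$, it gives at most $C(\theta)(r/n)^{1/3-\theta}$.

The decision to ask about a cell does not depend on the states in that
cell, and the position of $v$ in its cell is uniform. The cell of $v$ can
stick out only if $v$ is within distance $r$ of $\partial\Lambda_n$.
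Therefore
\[
 \Probcr(\text{$v$ is queried})\le
 C(\theta)\Big(\frac rn\Big)^{1/4-\theta}\frac{T(r)}{r^2}
 +C(\theta)\Big(\frac rn\Big)^{1/3-\theta}.
\]
By \eqref{eq:T}, and since $r\asymp n^{1/8}$, the right hand side is at
most
\[
 C(\theta)\,n^{\theta}\big(n^{-1/4-(7/4-\gamma)/8}+n^{-7/24}\big).
\]
Since $\gamma<7/4$ and $7/24>1/4$, a small enough $\theta$ gives the
theorem. \qed

\end{document}
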